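\documentclass[aps,pre,onecolumn,notitlepage]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dav}[1]{\overline{\langle #1\rangle}}
\newcommand{\Dt}{\widetilde D}
\newcommand{\EE}{\mathbb E}

\begin{document}

\title{Low-temperature saturation of the free-energy amplitude of a thick 1D interface:\\ exact bounds in the 1+1 Directed Polymer formulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a static one-dimensional interface of elastic constant $c$ in a Gaussian random-bond disorder of strength $D$ and correlation length $\xi>0$. Simulations and approximate theories indicate that the amplitude of its free-energy fluctuations follows $cD/T$ at high temperature and saturates below $T_c=(\xi cD)^{1/3}$. We prove that it stays bounded as $T\to0$, for an interface with continuous displacements that is discretized along its internal direction. For a step of the order of the Larkin length, the amplitude is at most a constant times $cD/\max(T,T_c)$, at all temperatures and all lengthscales, without logarithmic correction. We obtain a matching lower bound above $T_c$, and one that matches up to the square root of a logarithm below $T_c$. The same amplitude bounds the roughness, with exponent $2/3$, down to $T=0$. For the fully continuous interface we show that the amplitude never exceeds $cD/T$. The derivation rests on an exact sum rule for two polymers in the same disorder.
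\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A domain wall in a thin magnetic film is kept straight by its tension and distorted by the defects of the sample~\cite{Lemerle}. Like many other boundaries between two phases, it can be modelled as an elastic line in a random potential. A segment of this line is a 1+1 Directed Polymer (DP) whose length plays the role of a `time' $t$, and whose free-energy obeys the Kardar-Parisi-Zhang (KPZ) equation~\cite{KPZ,HHF}. The roughness exponent $\zeta=2/3$ is expected to be universal. The amplitude of the fluctuations is not, and it carries their dependence on the temperature $T$.

For an uncorrelated disorder the problem is solved~\cite{HHF,BQS,ACQ}. The stationary free-energy is a Brownian motion of the endpoint position, with amplitude $cD/T$, which diverges as $T\to0$. Agoritsas, Lecomte and Giamarchi argued, by scaling and variational methods, that a finite correlation length $\xi$ cuts off this divergence below $T_c=(\xi cD)^{1/3}$~\cite{ALG10,ALG13a}. They then observed the crossover numerically~\cite{ALG13b}, by fitting the central peak of the free-energy correlator for $t\le40$ and $T\ge0.35$. The same saturation follows from replica-symmetry-breaking arguments~\cite{KD,Dotsenko} and from a truncated non-perturbative renormalization group~\cite{Mathey}. None of these methods has a controlled error at low temperature and large scales.

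Rigorous results at $\xi>0$ are much weaker than these predictions. For a Gaussian walk in a correlated Gaussian potential, the best published bounds that we know are $3/5\le\zeta\le3/4$~\cite{Petermann,Mejane}. Infinite-volume states and their zero-temperature limit were constructed in Ref.~\cite{BL}, also with the exponent $3/4$. In a related zero-temperature model, a first power-law improvement of the linear bound on the energy variance is recent~\cite{BSS}. These results do not give the order of the fluctuations, and hence say nothing about their amplitude.

In this paper we bound the amplitude itself, uniformly in the temperature and in the lengthscale. We first express it through the `time' that two polymers spend at a distance of order $\xi$ before they merge. Gaussian integration by parts has been used in this spirit for the uncorrelated KPZ equation~\cite{GK}, and to relate height covariances to coalescence in the directed landscape~\cite{GQX}. Those works deal with solvable models. Here we use instead the positivity of the Karlin-McGregor determinants~\cite{KM}, which fixes the sign of the force between the two polymers and leads to a sum rule. At high temperature, the sum rule limits the merging `time' through thermal diffusion. At low temperature, we show that the disorder takes over this role.

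The paper is organized as follows. Sec.~\ref{sec:model} defines the model and states the results. Sec.~\ref{sec:two} establishes the sum rule. We apply it to the amplitude in Sec.~\ref{sec:amp} and to the roughness in Sec.~\ref{sec:rough}, and conclude in Sec.~\ref{sec:concl}. The appendices contain the elementary estimates and the proof of the lower bounds.

\section{1+1 Directed-Polymer formulation and results}
\label{sec:model}

\subsection{Model}

We use the semi-continuous interface~\cite{Kolton}, which is discretized with a step $a$ along its internal direction and has real displacements $X_n$. With $X_0=0$ and $t=Na$,
\begin{equation}
\mathcal H=\sum_{n=1}^{N}\frac{c}{2a}(X_n-X_{n-1})^2+\sum_{n=1}^{N-1}V_n(X_n),
\qquad
\overline{V_n(x)V_m(x')}=aD\,\delta_{nm}R_\xi(x-x').
\end{equation}
The potential is a centered Gaussian field and $R_\xi(x)=R(x/\xi)/\xi$. An overline denotes the disorder average and $\av{\cdot}$ the thermal average. The continuous model of Ref.~\cite{ALG13b} is the limit $a\to0$.

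The correlator $R$ is even and smooth, with bounded derivatives and $\int R=1$. We write
\begin{equation}
\phi(z)=-R'(z)=z\,\theta(z)
\end{equation}
and assume that, for some constant $A$ and all $z>0$,
\begin{equation}
\theta(z)>0,\qquad z/A\le-\theta'(z)/\theta(z)\le Az .
\label{hyp}
\end{equation}
This holds for the Gaussian correlator and for any finite positive mixture of Gaussians. The symbols $\lesssim$ and $\gtrsim$ denote inequalities up to a positive factor that depends \emph{only} on $R$.

The zero-temperature Larkin length is $L_0=c\xi^2/T_c$, and we assume $a\le L_0$. We also define
\begin{equation}
T_*=T_c\,(a/L_0)^2,\qquad E=c\xi^2/a=T_c\,L_0/a .
\end{equation}
Both are of order $T_c$ when $a$ is of order $L_0$. For comparison, the disorder simulated in Ref.~\cite{ALG13b} is generated with a `time'-step $1$, while $L_0\approx1.6$.

\subsection{Disorder free-energy fluctuations}

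Let $\bar F(t,y)$ be the free-energy of the polymer ending at $X_N=y$, minus its value without disorder. By the Statistical Tilt Symmetry (STS)~\cite{HF,ALG13a}, its law is invariant under translations of $y$. Its two-point correlators are
\begin{equation}
\bar C(t,y)=\overline{[\bar F(t,y)-\bar F(t,0)]^2},\qquad
\bar R(t,y)=\overline{\partial_y\bar F(t,y)\,\partial_y\bar F(t,0)}=\tfrac12\partial_y^2\bar C .
\end{equation}
We define the amplitude without any fit, as the area
\begin{equation}
\Dt_t(y)=\int_{-y}^{y}dy'\,\bar R(t,y')=\partial_y\bar C(t,y),\qquad y>0 .
\end{equation}
The amplitude $\Dt_\infty$ of Ref.~\cite{ALG13b} corresponds to $t\to\infty$ followed by $y\gg\xi$.

Our main result is that, for all $T>0$, all $t$ and all $y>0$,
\begin{equation}
\boxed{\;0\le\Dt_t(y)\le\Dt_+=K_+\,\frac{cD}{\max(T,T_*)}\;}
\label{upper}
\end{equation}
where $K_+$ depends only on $R$. In particular $\bar C(t,y)\le\Dt_+|y|$.

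Conversely, there is a constant $K_0$, depending only on $R$, such that for $y\ge\max(\xi,\sqrt{aT/c})$ and $t\ge K_0cy^2/T$,
\begin{equation}
\Dt_t(y)\gtrsim\frac{cD}{T+E\min\big\{E/T,\ \sqrt{\ln(t/a)}\big\}} .
\label{lower}
\end{equation}
For $a$ of order $L_0$ and in this range of $(t,y)$, the amplitude is therefore of order $cD/T$ above $T_c$. Below $T_c$ it is of order $cD/T_c$, up to a factor $\sqrt{\ln(t/a)}$ in the lower bound.

For the continuous interface we obtain, with no unknown constant,
\begin{equation}
\Dt_t(y)\le\frac{cD}{T}\int_{-y}^{y}dy'\,R_\xi(y')\le\frac{cD}{T}.
\label{cont}
\end{equation}
The middle term is the stationary value for the linearized KPZ equation. The non-linearity can thus only reduce the amplitude.

\subsection{Geometrical fluctuations and roughness}

For a free endpoint, the STS gives $B(t)=\dav{X_N^2}=Tt/c+B_{\rm dis}(t)$ with $B_{\rm dis}=\overline{\av{X_N}^2}$. We show that at all `times'
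\begin{equation}
B_{\rm dis}(t)\le\frac92\Big(\frac{\Dt_+}{c^2}\Big)^{2/3}t^{4/3}.
\label{roughness}
\end{equation}
This is the scaling form proposed in Refs.~\cite{ALG10,ALG13b}, with a prefactor that stays finite as $T\to0$.

\section{Two polymers in the same disorder}
\label{sec:two}

From now on we set $c=a=\xi=1$, so that energies are measured in units of $E$. Each row of the potential then has covariance $\epsilon R$, with $\epsilon=(a/L_0)^3\le1$, and $cD/\max(T,T_*)$ becomes $\epsilon/\max(T,\epsilon)$. At fixed $N$ the Gaussian elastic weight dominates the growth of $V_n$ and of its derivatives. The integrations by parts below therefore have no boundary terms.

Let $X$ and $X'$ be two thermally independent polymers in the same disorder. Their endpoints are either pinned at $y>0$ and $0$, or free with extra weights $e^{hX_N/T}$ and $1$, where $h>0$. We call $\mu_n$ and $\nu_n$ the thermal distributions of $X_n$ and $X'_n$, and set
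\begin{equation}
Y_n=X_n-X_n',\qquad f_n=V_n'(X_n)-V_n'(X_n'),\qquad J=\sum_{n=1}^{N-1}\dav{\phi(Y_n)} .
\end{equation}

\subsection{Exact expression of the amplitude}

For pinned endpoints, the substitution $X_n\to X_n+ny/N$ gives
\begin{equation}
\partial_y\bar F(t,y)=\sum_{n=1}^{N-1}\frac nN\av{V_n'(X_n)} .
\label{tilt}
\end{equation}
We multiply by $\bar F(t,0)$ and integrate by parts over the Gaussian field $V_n$. Differentiating $\bar F(t,0)$ produces $\nu_n$. Differentiating the thermal average produces terms proportional to $R'(0)$ and to $\iint\mu_n(x)\mu_n(w)R'(x-w)$, which vanish because $R'$ is odd. Hence $\overline{\bar F(t,0)\av{V_n'(X_n)}}=\epsilon\dav{R'(Y_n)}$. The same computation with $\bar F(t,y)$ in place of $\bar F(t,0)$ gives zero. Therefore
\begin{equation}
\Dt_t(y)=2\epsilon\sum_{n=1}^{N-1}\frac nN\dav{\phi(Y_n)} .
\label{exact}
\end{equation}
We shall see that each term is non-negative, so that $0\le\Dt_t(y)\le2\epsilon J$.

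We will also need the two-polymer version of this integration by parts. For any function $\mathcal O$ of the two paths,
\begin{equation}
\dav{\mathcal O\,V_n^{(j)}(X_n)}=-\frac\epsilon T\,
\overline{\Big\langle\mathcal O\Big[R^{(j)}(0)+R^{(j)}(Y_n)-\!\int\! dw\,(\mu_n+\nu_n)(w)R^{(j)}(X_n-w)\Big]\Big\rangle},
\label{ibp}
\end{equation}
and the same holds with $X$ and $X'$ exchanged.

\subsection{Non-crossing pairs}

Let $\mathcal G$ be the Gaussian density of variance $T$. Let $Z_n(x)$ be the partition function from the origin to $(n,x)$, which involves only the rows $m<n$. Read from its endpoint, each polymer is a Markov chain, with the same kernel for both:
\begin{equation}
P_n(x,w)=\mathcal G(x-w)\,e^{-V_{n-1}(w)/T}Z_{n-1}(w)/Z_n(x),\qquad P_1(x,w)=\delta(w).
\end{equation}
The determinants $\det[P_n(x_i,w_j)]$ are non-negative when the $x_i$ and the $w_j$ are ordered in the same way, since this is true of $\mathcal G$~\cite{KM}.

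For three points $x_1>x_2>x_3$ we write $p=x_1-x_2$ and $q=x_2-x_3$. For a function $\mu$ and an antisymmetric kernel $S$, we set
\begin{equation}
\mu\wedge S=\mu(x_1)S_{23}-\mu(x_2)S_{13}+\mu(x_3)S_{12},\qquad S_{ij}=S(x_i,x_j).
\end{equation}
We call $S$ \emph{admissible} at row $n$ if $S(x,x')\ge0$ for $x>x'$, and if $\mu_n\wedge S\ge0$ and $\nu_n\wedge S\ge0$. Three properties follow.

\emph{(i)} Admissibility is preserved when both arguments of $S$ are transported by $P_n$. Indeed, $S$ is then integrated against a $2\times2$ determinant, and $\mu_n\wedge S$ and $\nu_n\wedge S$ against a $3\times3$ determinant.

\emph{(ii)} The kernel $Q_n(x,x')=\mu_n(x)\nu_n(x')-\mu_n(x')\nu_n(x)$ is admissible. It is non-negative for $x>x'$ at $n=N$, hence at every $n$, and $\mu_n\wedge Q_n=\nu_n\wedge Q_n=0$.

\emph{(iii)} Admissibility is preserved under multiplication by $g(x-x')$, if $g\ge0$ is even and non-increasing on $\mathbb R_+$. Indeed,
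\begin{equation}
\mu\wedge(gS)=g(p+q)\,\mu\wedge S+[g(q)-g(p+q)]\,\mu(x_1)S_{23}+[g(p)-g(p+q)]\,\mu(x_3)S_{12}.
\label{wedge}
\end{equation}

Let $\Gamma$ be a product of such functions of the $Y_m$ with $m\ge n$. Then for any antisymmetric function $\mathcal K$,
\begin{equation}
\av{\Gamma\,\mathcal K(X_n,X_n')}=\int_{x>x'}S(x,x')\,\mathcal K(x,x'),\qquad S\text{ admissible}.
\label{rep}
\end{equation}
In particular $\av{\phi(Y_n)}\ge0$.

We also need to describe a single step. Let the two polymers be at $u>u'$ on row $n+1$, and write $P=P_{n+1}$. Then
\begin{equation}
P(u,x)P(u',x')=\Delta(x,x')\,\mathbf 1_{x>x'}+\Sigma(x,x').
\end{equation}
Here $\Delta\ge0$ is the $2\times2$ determinant, and $\Sigma=P(u,\min\{x,x'\})P(u',\max\{x,x'\})$ is symmetric in $(x,x')$. Odd functions of $Y_n$ average to zero on $\Sigma$, and we say that these pairs have \emph{merged}.

We denote by $\EE_n$ the disorder average of the integral over $u>u'$ with weight $Q_{n+1}$, followed by this step. We set $r'=u-u'$. We set $r=x-x'$ on the part $\Delta$, and $r=0$ for merged pairs.

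\subsection{Sign of the relative force}

By \eqref{ibp} and \eqref{rep},
\begin{equation}
\dav{\Gamma f_n}=-\frac\epsilon T\,\overline{\int_{x>x'}\!S(x,x')\!\int\! dw\,(\mu_n+\nu_n)(w)\big[\phi(x-w)+\phi(w-x')+\phi(x'-x)\big]} .
\label{force0}
\end{equation}
The bracket is totally antisymmetric in $(x,w,x')$. Ordering the three points gives
\begin{equation}
\dav{\Gamma f_n}=\frac\epsilon T\,\overline{\int_{x_1>x_2>x_3}\omega(p,q)\;(\mu_n+\nu_n)\wedge S}\ \ge0,
\qquad
\omega(p,q)=\phi(p)+\phi(q)-\phi(p+q).
\label{force}
\end{equation}
The sign holds because $\theta$ is decreasing, and
\begin{equation}
\omega=p\,[\theta(p)-\theta(p+q)]+q\,[\theta(q)-\theta(p+q)].
\label{omega}
\end{equation}

Next, the mean of $X_n-X_{n-1}$ given $X_n=x$ is $-T\partial_x\ln Z_n(x)$. Applying \eqref{tilt} to the polymer of length $n$, we get
\begin{equation}
\dav{\Gamma\,(Y_n-Y_{n-1})}=\frac1n\dav{\Gamma Y_n}+\sum_{m<n}\frac mn\dav{\Gamma f_m}\ \ge0 .
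\label{drift}
\end{equation}
With any weight that favors short distances, the two polymers therefore approach each other on average as $n$ decreases.

\subsection{Sum rule}

Fix a length $\lambda>0$. Let $g(z)=e^{-|z|/\lambda}$ and $\Psi(z)=\int_0^zg$. Then
\begin{equation}
\dav{\Psi(Y_{n+1})-\Psi(Y_n)}=\dav{g(Y_{n+1})(Y_{n+1}-Y_n)}+\EE_n[b],
\qquad b=\int_r^{r'}dz\,[g(z)-g(r')]\ge0 .
\end{equation}
The first term on the right is non-negative by \eqref{drift}, and the left side telescopes. Since $|\Psi|\le\lambda$,
\begin{equation}
\sum_n\EE_n[g(r')(r'-r)]\le\lambda,\qquad\sum_n\EE_n[b]\le\lambda ,
\label{tele}
\end{equation}
and every term of these two sums is non-negative.

Integrating by parts over $X_n$ and $X_n'$ in the thermal average gives, for any weight $\Gamma$ that depends on the paths through $Y$,
\begin{equation}
\av{\Gamma f_n}-2T\av{\partial\Gamma/\partial Y_n}+\av{\Gamma(Y_n-Y_{n-1})}=\av{\Gamma(Y_{n+1}-Y_n)} .
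\label{SD}
\end{equation}
We choose $\Gamma=g(Y_{n+1})g(Y_n)$. On merged pairs the right side reduces to the average of $g(r')\,r'\,g(Y_n)\le g(r')\,r'$. Its disorder average is thus at most
\begin{equation}
\EE_n[g(r')g(r)(r'-r)]\le\EE_n[g(r')^2(r'-r)]+2\,\EE_n[b].
\label{split}
\end{equation}
To check \eqref{split}, put $v=(r'-r)/\lambda$, so that $b=\lambda g(r')(e^v-1-v)$. Since $g(r')\le\min(1,e^{-v})$,
\[
g(r')[g(r)-g(r')](r'-r)=\lambda g(r')^2v(e^v-1)\le\lambda g(r')\,|v|(1-e^{-|v|})\le2b .
\]
By \eqref{tele}, used at the scales $\lambda/2$ and $\lambda$, the right side of \eqref{split} sums to at most $3\lambda$.

Let $\widetilde Q_n$ be the admissible kernel at row $n$ associated with the weight $g(Y_{n+1})$. Let $M_n(r)=\int dx\,\widetilde Q_n(x+r,x)$. The third term of \eqref{SD} has a non-negative average by \eqref{drift}. Dropping it, we obtain the sum rule
\begin{equation}
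\sum_{n=1}^{N-1}\mathcal X_n+\frac{2T}{\lambda}\sum_{n=1}^{N-1}\overline{\int_0^\infty dr\,g(r)M_n(r)}\le3\lambda,
\qquad
\mathcal X_n=\dav{g(Y_{n+1})g(Y_n)f_n}\ge0 .
\label{sumrule}
\end{equation}
It holds for all $\lambda$, $T$ and $N$. Its first term comes from the disorder and its second from thermal diffusion.

The factor $g(Y_{n+1})$ in $M_n$ is easily removed. Suppose that $r\in[\lambda,2\lambda]$. Then either $r'\le3\lambda$ and $g(r')\ge e^{-3}$, or $r'>3\lambda$ and $b\gtrsim\lambda$. By \eqref{tele}, any function $\psi\ge0$ supported in $[\lambda,2\lambda]$ satisfies
\begin{equation}
\sum_n\EE_n[\psi(r)]\lesssim\sup\psi+\sum_n\overline{\int dr\,\psi(r)M_n(r)} .
\label{remove}
\end{equation}

\section{Temperature-dependence of the amplitude}
\label{sec:amp}

\subsection{Thermal bound}

The second term of \eqref{sumrule}, together with \eqref{remove}, bounds the number of steps spent at a distance of order $\lambda$:
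\begin{equation}
\sum_n\EE_n\big[\mathbf 1_{\lambda\le r\le2\lambda}\big]\lesssim1+\lambda^2/T .
\label{thermal}
\end{equation}
We sum over $\lambda=2^j$, $j\in\mathbb Z$, using $\phi(r)\le2\lambda\theta(\lambda)$ on $[\lambda,2\lambda]$. For $T\le1$ this gives
\begin{equation}
J\lesssim1/T .
\label{Jthermal}
\end{equation}
Appendix~\ref{app:high} extends \eqref{Jthermal} to $T\ge1$, where a thermal step is larger than $\xi$.

\subsection{Saturation at low temperature}

It remains to show that $\epsilon J\lesssim1$ uniformly in $T$, which we do with the first term of \eqref{sumrule}. The quantity $\mathcal X_n$ measures the thermal spread of a third polymer around the pair, divided by $T$. This spread can be small only if the pair sits in strongly curved wells. We show that the mean curvature of these wells is itself bounded by $\mathcal X_n$.

We fix $\lambda$, write $\hat z=\min(z,1)$, and omit the row index where possible. Let $0\le\Upsilon\le1$ be a fixed smooth function, equal to $1$ on $[1,2]$ and vanishing outside $[1/2,3]$. We define
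\begin{equation}
\Xi(p,q)=\omega(p,q)[g(q)-g(p+q)],\qquad
\gamma(r)=\frac{\hat\lambda}{1+\lambda^2}\,\theta(r)\Upsilon(r/\lambda).
\end{equation}
By \eqref{wedge} and \eqref{force},
\begin{equation}
\mathcal X_n=\frac\epsilon T\overline{\int_{x_1>x_2>x_3}\!\Big[\Xi(p,q)\mu(x_1)\widetilde Q_{23}+\Xi(q,p)\mu(x_3)\widetilde Q_{12}+\omega\,g(p+q)\,\mu\wedge\widetilde Q\Big]}+(\mu\to\nu),
\label{Xn}
\end{equation}
where every term is non-negative.

\paragraph{The mean curvature is bounded by $\mathcal X_n$.}
Let $U=V_n''(x)+V_n''(x')$ and $\sigma(z)=R''(z)-R''(0)$. Equation~\eqref{ibp} with $j=2$ gives, with $r=x-x'$,
\begin{equation}
\overline{\int_{x>x'}\!\widetilde Q\,\gamma(r)\,U}
=\frac\epsilon T\overline{\int_{x>x'}\!\widetilde Q\,\gamma(r)\!\int\! dw\,(\mu+\nu)(w)\big[\sigma(x-w)+\sigma(x'-w)-\sigma(r)\big]} .
\end{equation}
We order the three points and set $\kappa=\sigma(p)+\sigma(q)-\sigma(p+q)$. The bracket equals $2\sigma(p)-\kappa$ for $w=x_1$, $\kappa$ for $w=x_2$, and $2\sigma(q)-\kappa$ for $w=x_3$. We eliminate $\mu(x_2)\widetilde Q_{13}$ in favor of $\mu\wedge\widetilde Q$. The part of the integrand that contains $\mu$ becomes
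\begin{gather}
\Lambda(p,q)\,\mu(x_1)\widetilde Q_{23}+\Lambda(q,p)\,\mu(x_3)\widetilde Q_{12}-\kappa\,\gamma(p+q)\,\mu\wedge\widetilde Q,\\
\Lambda(p,q)=2\sigma(p)\gamma(q)+\kappa\,[\gamma(p+q)-\gamma(q)],\nonumber
\end{gather}
and the part that contains $\nu$ has the same form. Appendix~\ref{app:kernels} shows that
\begin{equation}
|\Lambda(p,q)|\lesssim\Xi(p,q),\qquad|\kappa|\,\gamma(p+q)\lesssim\omega\,g(p+q).
\label{kern1}
\end{equation}
A term-by-term comparison with \eqref{Xn} yields
\begin{equation}
\overline{\int_{x>x'}\widetilde Q\,\gamma(r)\,U}\lesssim\mathcal X_n .
\label{curv}
\end{equation}

\paragraph{The curvature limits the localization of the pair.}
At fixed $r$ and fixed disorder, let $\rho(x)=\widetilde Q(x+r,x)$, whose mass is $M=M_n(r)$. This function is the product of three factors:
\begin{itemize}
\item the Boltzmann factor $e^{-[V_n(x+r)+V_n(x)]/T}$;
\item the product $Z_n(x+r)Z_n(x)$;
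\item a positive mixture of $2\times2$ determinants of $\mathcal G$.
\end{itemize}
Each of the last two is $e^{-x^2/T}$ times a positive mixture of exponentials of $x$, and such a mixture is log-convex. Hence $-T(\ln\rho)''\le4+U$, and
\begin{equation}
k\equiv T\int dx\,\frac{\rho'^2}{\rho}=-T\int dx\,\rho\,(\ln\rho)''\le\int dx\,\rho\,(4+U).
\label{fisher}
\end{equation}
By the Cauchy-Schwarz inequality, $\sup\rho\le\frac12\int|\rho'|\le\frac12\sqrt{Mk/T}$.

Now fix any point $w$, and let $d$ be its distance to the nearer of $x$ and $x+r$. The set of $x$ for which $d<d_0$ has length at most $4d_0$. At least half of the mass of $\rho$ therefore satisfies
\begin{equation}
d^2\ge TM/(16k).
\label{spread}
\end{equation}

\paragraph{The spread bounds $\mathcal X_n$ from below.}
Admissibility gives $\mu(x_2)\widetilde Q_{13}\le\mu(x_1)\widetilde Q_{23}+\mu(x_3)\widetilde Q_{12}$. The bracket in \eqref{Xn} is thus at least
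\[
\tfrac12\Big[\Xi(p,q)\mu(x_1)\widetilde Q_{23}+\Xi(q,p)\mu(x_3)\widetilde Q_{12}+\min\{\Xi(p,q),\Xi(q,p)\}\,\mu(x_2)\widetilde Q_{13}\Big].
\]
Consider a pair at distance $r$ and a third point $w$ drawn from $\mu$. The weight of this configuration is $\Xi(d,r)$ if $w$ lies outside the pair, and $\Xi(d,r-d)$ if it lies inside. For $r\in[\lambda/2,3\lambda]$, Appendix~\ref{app:kernels} shows that both weights satisfy
\begin{equation}
\Xi\gtrsim\min(\lambda,1/\lambda)\,\min\{d^2,\theta(r)\}.
\label{kern2}
\end{equation}
We integrate over $x$ with \eqref{spread}, and then over $w$, using $\int\mu=1$:
\begin{equation}
\mathcal X_n\gtrsim\epsilon\min(\lambda,1/\lambda)\;\overline{\int dr\,\Upsilon(r/\lambda)\min\Big\{\frac{M^2}{k},\frac{\theta M}{T}\Big\}} .
\label{CR}
\end{equation}
The explicit factor $1/T$ of \eqref{Xn} has cancelled in the term $M^2/k$.

\paragraph{Closing the inequalities.}
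For a function $\mathcal F$ of $(n,r)$ and of the disorder, write $[\mathcal F]_\lambda=\sum_n\overline{\int dr\,\Upsilon(r/\lambda)\mathcal F}$. Let $H=[\theta M]_\lambda$, which is finite, and $\theta_\lambda=\theta(\lambda/2)$. The sum rule gives $\sum_n\mathcal X_n\le3\lambda$. Combining it with \eqref{curv} and \eqref{fisher}, and then with \eqref{CR}, we get
\begin{equation}
[\theta k]_\lambda\lesssim H+1+\lambda^3,\qquad
\big[\min\{M^2/k,\ \theta M/T\}\big]_\lambda\lesssim\frac{1+\lambda^2}{\epsilon}.
\end{equation}
We split $H$ according to which term attains the minimum. Where it is $M^2/k$, we write $\theta M=(\theta^2k)^{1/2}(M^2/k)^{1/2}$ and use the Cauchy-Schwarz inequality:
\begin{equation}
H\lesssim T\,\frac{1+\lambda^2}{\epsilon}+\Big[\theta_\lambda\,(H+1+\lambda^3)\,\frac{1+\lambda^2}{\epsilon}\Big]^{1/2}.
\end{equation}
Since $\epsilon\le1$ and $\theta_\lambda\lesssim1$, this implies $\epsilon H\lesssim(1+\lambda^3)(T+\sqrt{\theta_\lambda})$. The thermal term of \eqref{sumrule} gives in addition $H\lesssim\theta_\lambda\lambda^2/T$. We use the first bound for $T\le\sqrt{\theta_\lambda}$ and the second otherwise. At every temperature,
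\begin{equation}
\epsilon H\lesssim(1+\lambda^3)\sqrt{\theta_\lambda}.
\end{equation}
By \eqref{hyp}, $\theta$ decays at least as fast as a Gaussian. Using \eqref{remove} and summing over dyadic scales, we conclude that
\begin{equation}
\epsilon J\lesssim\sum_{\lambda=2^j}\lambda\,(1+\lambda^3)\sqrt{\theta_\lambda}\lesssim1 .
\end{equation}
Together with \eqref{Jthermal}, this proves
\begin{equation}
2\epsilon J\le K_+\frac{\epsilon}{\max(T,\epsilon)}=\Dt_+
\label{Jbound}
\end{equation}
for both choices of endpoints. By \eqref{exact}, Eq.~\eqref{upper} follows. The lower bound \eqref{lower} is proved in Appendix~\ref{app:lower}.

The peak $\bar R(t,0)$, which is the quantity plotted in Ref.~\cite{ALG13b}, stays bounded as well. Indeed $\partial_y^2\bar F\le1$, so that for any $z>0$,
\[
|\partial_y\bar F(t,0)|\le\max_\pm\,[\bar F(t,0)-\bar F(t,\pm z)]/z+z/2 .
\]
Choosing $z=\Dt_+^{1/3}$ gives $\bar R(t,0)\lesssim\Dt_+^{2/3}$. In the original units this reads $(c\Dt_+/a)^{2/3}$, which is of order $cD/(\xi T_c)$ at low temperature when $a$ is of order $L_0$.

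\subsection{Continuous interface}

We return here to the original units. For $a\to0$, each polymer read from its endpoint is a diffusion with drift $-\partial_xF/c$, where $F$ is the total free-energy, and with variance $T/c$ per unit `time'. The determinants of its transition kernel are non-negative~\cite{KM}, so \eqref{rep} and \eqref{force} still hold. Equation~\eqref{exact} becomes
\[
\Dt_t(y)=2D\int_0^tds\,\frac st\,\dav{-R_\xi'(Y_s)} .
\]
We apply It\^o's formula to $\Psi(z)=\int_0^zR_\xi$, and express the drift through the continuous form of \eqref{tilt}:
\begin{equation}
\frac{d}{ds}\dav{\Psi(Y_s)}=\frac Tc\dav{-R_\xi'(Y_s)}+\frac1s\dav{Y_sR_\xi(Y_s)}+\frac1c\int_0^sds'\,\frac{s'}{s}\dav{R_\xi(Y_s)f_{s'}} .
\end{equation}
Since $R_\xi$ is positive and decreasing on $\mathbb R_+$, all three terms on the right are non-negative. Integration from $0$ to $t$ gives $\int_0^tds\,\dav{-R_\xi'(Y_s)}\le(c/T)\Psi(y)$, which proves \eqref{cont}.

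\section{Temperature-dependence of the roughness}
\label{sec:rough}

We now convert the bound on the amplitude into a bound on the displacements by tilting the endpoint, as is usually done for solvable models~\cite{BQS}. With $c=a=\xi=1$, let
\begin{equation}
\Phi(h)=-T\ln\int dy\,Z_N(y)\,e^{hy/T}+Nh^2/2 .
\end{equation}
The substitution $X_n\to X_n+nh$ shows that $\Phi(h)$ equals $\Phi(0)$ computed in the potential $V_n(\cdot+nh)$. Hence $\Phi'(h)=\sum_nn\av{V_n'(X_n)}_h$. The computation that led to \eqref{exact} then applies to the pair with free endpoints, and \eqref{Jbound} gives
\begin{equation}
\partial_h\overline{[\Phi(h)-\Phi(0)]^2}=2\epsilon\sum_nn\dav{\phi(Y_n)}\le N\Dt_+ .
\end{equation}
The function $\Phi(h)-Nh^2/2$ is concave, and its slope at $h=0$ is $-\av{X_N}$. For $h>0$ we deduce
\begin{equation}
\av{X_N}\le Nh/2+[\Phi(0)-\Phi(h)]/h .
\end{equation}
By reflection symmetry, $B_{\rm dis}$ is twice the mean square of the positive part of $\av{X_N}$. Therefore
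\begin{equation}
B_{\rm dis}\le2\Big[Nh/2+\sqrt{N\Dt_+/h}\Big]^2 .
\end{equation}
The choice $h=(\Dt_+/N)^{1/3}$ gives \eqref{roughness}.

At fixed $N$, the free-energies converge to the ground-state energies as $T\to0$. Likewise, $\av{X_N}$ converges to the endpoint of the ground state, which is almost surely unique. By Fatou's lemma, the bounds $\bar C(t,y)\le\Dt_+|y|$ and \eqref{roughness} also hold at $T=0$, with $\Dt_+=K_+cD/T_*$.

\section{Conclusion}
\label{sec:concl}

We have shown that a finite correlation length removes the low-temperature divergence of the free-energy amplitude at all lengthscales. For a step $a$ of the order of the Larkin length, the amplitude is at most of order $cD/\max(T,T_c)$, and the disorder roughness at most of order $[D/(c\max(T,T_c))]^{2/3}t^{4/3}$. The saturation observed in Ref.~\cite{ALG13b} on the central peak of the correlator thus bounds its whole area, for arbitrarily long interfaces and down to $T=0$.

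The results have four limitations.
\begin{itemize}
\item The saturation bound exceeds $cD/T_c$ by a factor of order $(L_0/a)^2$. It is finite for every $a>0$ but does not survive the limit $a\to0$. For the continuous interface we have proved only \eqref{cont}.
\item Below $T_c$, the lower bound loses a factor $\sqrt{\ln(t/a)}$ and requires $t\gtrsim cy^2/T$. For $t\to\infty$ at fixed $T$, it gives only an amplitude at least proportional to $T$.
\item We have proved neither that $\Dt_t(y)$ converges at large $t$ and $y$, nor that it is monotonic in $T$. Our bounds apply to all of its limit points.
\item Assumption \eqref{hyp} excludes correlators with negative lobes, such as the cubic spline simulated in Ref.~\cite{ALG13b}.
\end{itemize}
We expect that the first two could be lifted by a better control of the rare deep wells near the point where two polymers merge.

\appendix

\section{Inequalities on the three-point kernels}
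\label{app:kernels}

By \eqref{hyp}, $\theta(p+q)\le\theta(q)e^{-p(p+q)/2A}$. Equation~\eqref{omega} then gives
\begin{equation}
\omega(p,q)\gtrsim q\,\theta(q)\,\hat p\;\widehat{p+q},
\label{A1}
\end{equation}
and the same with $p$ and $q$ exchanged. The function $\sigma$ is even, vanishes at $0$, and is bounded together with its derivatives. Hence
\begin{equation}
|\sigma(p)|\lesssim\hat p^2,\qquad|\kappa|\lesssim\hat p\,\hat q .
\label{A2}
\end{equation}

Let $q\in[\lambda/4,3\lambda]$. Then $g(q)-g(p+q)\gtrsim\min(p/\lambda,1)$. Treating the cases $\lambda\le1$ and $\lambda\ge1$ separately, one finds $\lambda\,\widehat{p+q}\,\min(p/\lambda,1)\gtrsim\hat\lambda\hat p$. By \eqref{A1},
\begin{equation}
\Xi(p,q)\gtrsim\hat\lambda\,\theta(q)\,\hat p^2 .
\label{A3}
\end{equation}

\emph{Proof of \eqref{kern1}.} Equations \eqref{A2} and \eqref{A3} give $|\sigma(p)|\gamma(q)\lesssim\Xi(p,q)$. On the support of $\gamma$, \eqref{hyp} gives
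\[
|\gamma'(z)|\lesssim\hat\lambda\,\theta(z)/\lambda\lesssim\hat z\,\theta(z)\,|g'(z)| .
\]
Integrating from $q$ to $p+q$, we get $|\gamma(p+q)-\gamma(q)|\lesssim\widehat{p+q}\;\theta(q)\,[g(q)-g(p+q)]$. After multiplication by $|\kappa|\lesssim\hat p\,q$, this is $\lesssim\Xi(p,q)$ by \eqref{A1}. This proves the bound on $\Lambda$.

If $\gamma(p+q)\neq0$, then $g(p+q)\ge e^{-3}$ and $\hat\lambda\lesssim\widehat{p+q}$. Hence $|\kappa|\gamma(p+q)\lesssim\hat p\,q\,\widehat{p+q}\;\theta(q)\lesssim\omega\,g(p+q)$.

\emph{Proof of \eqref{kern2}.} Both weights have the form $\Xi(d,q)$ with $r/2\le q\le r$. Thus $q\in[\lambda/4,3\lambda]$ and $\theta(q)\ge\theta(r)$. For $\lambda\le1$ we have $\theta(q)\gtrsim1$, and \eqref{A3} gives $\Xi\gtrsim\lambda\hat d^2$. For $\lambda\ge1$ and $d\ge1$, it gives $\Xi\gtrsim\theta(r)$. For $\lambda\ge1$ and $d\le1$, the exchanged form of \eqref{A1} gives $\omega\gtrsim d$, so that $\Xi\gtrsim d^2/\lambda$.

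\section{Distribution of the distance for $T\ge1$}
\label{app:high}

Let $\mu^0$, $\nu^0$ and $Q_n^0$ be the quantities at row $n$ computed with $V_n$ set to zero. Then
\[
Q_n(x,x')=Q_n^0(x,x')\,\frac{e^{-[V_n(x)+V_n(x')]/T}}{\int\mu^0e^{-V_n/T}\int\nu^0e^{-V_n/T}} .
\]
We average the last factor over $V_n$. Jensen's inequality bounds it from below by $e^{-\epsilon R(0)/T^2}$. Applied to the two denominators, it bounds it from above by $e^{8\epsilon R(0)/T^2}$. For $T\ge1$, the averages of $Q_n$ and $Q_n^0$ therefore agree up to constant factors.

At fixed $x+x'$, the product $Z_n(x)Z_n(x')$ is a positive mixture of functions $e^{-r^2/4T}\cosh(rr''/2T)$. The determinant from row $n+1$ is a positive mixture of functions $e^{-r^2/4T}\sinh(rr'/2T)$. For any set of rows, it follows that
\begin{equation}
\mathcal M(r)\equiv\sum_n\overline{\int dx\,Q_n(x+r,x)}\ \asymp\ r\,e^{-r^2/2T}\,\Theta(r),
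\label{B1}
\end{equation}
where $\asymp$ means both $\lesssim$ and $\gtrsim$. The function $\Theta$ is an even positive mixture of exponentials. It is thus log-convex, and non-decreasing on $\mathbb R_+$.

Equation~\eqref{thermal} with $\lambda=\sqrt T$ gives $\Theta(\sqrt T)\lesssim1/T$. Hence $\mathcal M(r)\lesssim r/T$ for $r\le\sqrt T$, and these distances contribute $\lesssim1/T$ to $J$. By \eqref{thermal}, the larger distances contribute $\lesssim\sum_{\lambda\ge\sqrt T}\lambda^3\theta(\lambda)/T\lesssim1/T$. This proves \eqref{Jthermal} for $T\ge1$.

\section{Lower bound on the amplitude}
\label{app:lower}

We take pinned endpoints. Let $\ell=\max(1,\sqrt T)$, $y\ge\ell$ and $N\ge K_0y^2/T$. We first choose a large constant $K$, and then $K_0$, both depending only on $R$. In this appendix $g$ is even, equal to $1$ on $[0,K\ell]$, and decreases linearly to $0$ on $[K\ell,2K\ell]$. Let $\Psi(z)=\int_0^zg$ and $\mathcal S_n=\dav{\Psi(Y_n)}$, so that $\mathcal S_N\ge\ell$.

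\paragraph{The pair merges in the last half of the rows.}
By the STS, $\EE_n[r]=\dav{Y_n}=ny/N\le y$. The distances $r>16Ky$ therefore contribute at most $\ell/8$ to $\mathcal S_n$. By \eqref{thermal}, the smaller distances contribute $\lesssim\ell y^2/T$ to $\sum_n\mathcal S_n$. For $K_0$ large, there is thus a row $n_0\ge N/2$ with $\mathcal S_{n_0}\le\ell/4$.

\paragraph{Merging requires short distances.}
On the part $\Delta$, concavity gives $\Psi(r')-\Psi(r)\le g(r)(r'-r)$. On merged pairs, the loss $\Psi(r')$ is at most $r'g(Y_n)$ unless $|Y_n|>K\ell$. Hence
\begin{equation}
\mathcal S_{n+1}-\mathcal S_n\le\dav{g(Y_n)(Y_{n+1}-Y_n)}+e_n ,
\end{equation}
where $e_n$ is the contribution of $\Psi(r')$ from merged pairs with $|Y_n|>K\ell$.

The merged pairs of all rows have total mass at most $1$. Those with $r'\le\ell/4$ therefore contribute at most $\ell/4$ to $\sum_ne_n$. For the others we use $\Sigma/\Delta=1/(e^{r'|Y_n|/T}-1)$ together with \eqref{thermal}. Their contribution is
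\[
\lesssim K\ell\sum_{\lambda=2^jK\ell,\ j\ge0}e^{-\lambda\ell/4T}\,(1+\lambda^2/T).
\]
Since $\ell^2\ge T$, this is less than $\ell/4$ for $K$ large, uniformly in $T$. Consequently
\begin{equation}
\sum_{n\ge n_0}\dav{g(Y_n)(Y_{n+1}-Y_n)}\ge\ell/4 .
\end{equation}

We now apply \eqref{SD} with $\Gamma=g(Y_n)$. We have $\av{g(Y_n)Y_{n-1}}\ge0$ by \eqref{rep}, and $T|g'(r)|\le r$. With $\mathcal W=\sum_{n\ge n_0}\EE_n[r\,\mathbf 1_{r\le2K\ell}]$, we obtain
\begin{equation}
\ell/4\le3\mathcal W+\sum_{n\ge n_0}\dav{g(Y_n)f_n}.
\label{C1}
\end{equation}
The bracket in \eqref{force0} is $\lesssim r$ in absolute value, so the last sum is $\lesssim\mathcal W/T$.

\paragraph{Case $T\le1$.}
Here $\ell=1$, and \eqref{C1} gives $\mathcal W\gtrsim T$.

The force can also be bounded by $|f_n|\le r\sup|V_n''|$. Integration by parts over the disorder gives $\dav{V_n'(X_n)^2}\lesssim T^{-2}\le N^2$. Integration by parts over the path gives, for $\widetilde X_n=X_n-ny/N$,
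\[
\sum_n\av{(\widetilde X_n-\widetilde X_{n-1})^2}=T(N-1)-\sum_n\av{\widetilde X_nV_n'(X_n)} .
\]
Together these imply $\dav{X_n^2}\lesssim N^6$, and the same holds for $X'$. Outside an event of joint probability $\lesssim N^{-10}$, both polymers therefore lie in $[-N^8,N^8]$ at row $n$, and $|V_n''|\lesssim\sqrt{\ln N}$ on this interval, by the standard bound on the maximum of a smooth Gaussian field. By the Cauchy-Schwarz inequality, the exceptional events contribute $\lesssim N^{-3}$ to \eqref{C1}. Hence $\mathcal W\gtrsim1/\sqrt{\ln N}$.

Finally, $\phi(r)\gtrsim r$ for $r\le2K$, and $n/N\ge1/2$ for $n\ge n_0$. Equation~\eqref{exact} gives $\Dt_t(y)\gtrsim\epsilon\max\{T,1/\sqrt{\ln N}\}$.

\paragraph{Case $T\ge1$.}
Here \eqref{C1} gives $\mathcal W\gtrsim\ell=\sqrt T$. We apply \eqref{B1} to the rows $n\ge n_0$. Since $\Theta$ is non-decreasing, $\Theta(2K\ell)\gtrsim1/T$. On the other hand, \eqref{thermal} gives $\Theta(4K\ell)\lesssim1/T$. By log-convexity,
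\[
\Theta(0)\ge\Theta(2K\ell)^2/\Theta(4K\ell)\gtrsim1/T .
\]
Thus $\mathcal M(r)\gtrsim r/T$ for $r\le1$, and \eqref{exact} gives $\Dt_t(y)\gtrsim\epsilon/T$. In the original units, the two cases together give \eqref{lower}.

\end{document}
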